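\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\scal}{{\rm scal}}
\newcommand{\hyp}{{\rm hyp}}
\newcommand{\spt}{{\rm spt}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\res}{\mathbin{\llcorner}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{Macroscopic scalar curvature at all scales at a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
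Let $g$ be a metric on a closed hyperbolic $n$-manifold, $n\geq 3$, whose volume is at most the hyperbolic volume.
We prove that the universal cover contains one point around which the ball of every radius $r>0$ has at least $c_n$ times the volume of the hyperbolic ball of radius~$r$.
The volume threshold and the growth rate are optimal, and $c_n$ cannot be taken equal to~$1$.
A similar statement holds for every closed manifold of nonzero simplicial volume, with no assumption on its fundamental group.
The proof rests on a localization theorem: the parts of a manifold which are collapsed, at whatever scale, can be discarded without any increase in volume.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature is an upper bound on the volume of infinitesimal balls.
According to a conjecture of Schoen~\cite{Sch}, a metric on a closed hyperbolic $n$-manifold with $\scal \geq -n(n-1)$ has at least the hyperbolic volume.
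Guth~\cite{Guth10,Guth11} proposed to replace infinitesimal balls with balls of a given radius in the universal cover.

For a closed Riemannian $n$-manifold~$M$ and a point~$x$ of its universal cover~$\tM$, we write
\[
V(x,r)=\vol\, B_{\tM}(x,r).
\]
We denote by $V_\kappa(r)$ the volume of a ball of radius~$r$ in the hyperbolic $n$-space of curvature~$-\kappa^2$.
The \emph{macroscopic scalar curvature} at~$x$ at scale~$r$ is at least that of the hyperbolic metric precisely when $V(x,r)\leq V_1(r)$.

\begin{conjecture}[Guth~\cite{Guth11}] \label{conj}
Let $(M,\hyp)$ be a closed hyperbolic $n$-manifold and let $g$ be a metric on~$M$ with $\vol(M,g)<\vol(M,\hyp)$.
Then for every $r>0$ there is a point $x\in\tM$ with $V(x,r)>V_1(r)$.
\end{conjecture}

Chodosh and Vikman~\cite{CV} recently proved this for surfaces.
In higher dimension, the results in the literature are of two kinds.
The first has the optimal hypothesis, but is only asymptotic.

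\begin{theorem}[Besson--Courtois--Gallot~\cite{BCG95}] \label{theo:BCG}
Under the hypothesis of Conjecture~\ref{conj}, its conclusion holds for all $r$ larger than some radius which depends on the metric~$g$.
\end{theorem}

Results of the second kind concern definite radii, but ask for a much smaller volume.
Guth~\cite{Guth11} treated $r=1$ when $\vol(M,g)\leq\delta_n\vol(M,\hyp)$; see also~\cite{BS}.
He asked whether the same hypothesis suffices for all $r\geq1$.
This was confirmed by Karam~\cite{Kar} for surfaces and by Balacheff and Karam~\cite{BK} for negatively curved metrics.
For arbitrary metrics, Sabourau obtained more under an absolute bound on the volume: the center can be chosen independently of the radius.

\begin{theorem}[Sabourau~\cite{Sab}] \label{theo:Sab}
If $M$ is a closed hyperbolic $n$-manifold and $\vol(M,g)\leq\delta_n$, then there is a point $x_0\in\tM$ with $V(x_0,r)\geq V_1(r)$ for every $r\geq1$.
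\end{theorem}

For centers depending on~$r$, the hypothesis was weakened by Alpert~\cite{Alp} to $\vol(M,g)^2\leq\delta_n\vol(M,\hyp)$.
Zhang~\cite{Zh} then weakened it to $\vol(M,g)\leq\delta_n\vol(M,\hyp)$, which answers Guth's question.

\medskip

Our main result combines the optimal hypothesis of Theorem~\ref{theo:BCG} with the single center of Theorem~\ref{theo:Sab}, and it applies to every radius.
See Theorem~\ref{theo:ball} and Corollary~\ref{coro:degree} for more general statements.

\begin{theorem} \label{theo:hyp}
For every $n\geq3$ there is a constant $c_n>0$ with the following property.
Let $(M,\hyp)$ be a closed hyperbolic $n$-manifold, let $g$ be any metric on~$M$, and define~$\kappa$ by $\kappa^n\,\vol(M,g)=\vol(M,\hyp)$.
Then there is a point $x_0\in\tM$ such that
\[
V(x_0,r)\geq c_n\,V_\kappa(r)\qquad\text{for every } r>0.
\]

Equivalently, suppose that every point~$x$ is the center of some ball, of a radius~$r(x)$ depending arbitrarily on~$x$, with $V(x,r(x))<c_nV_1(r(x))$.
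Then $\vol(M,g)>\vol(M,\hyp)$.
\end{theorem}

The value of~$\kappa$ is optimal, as the multiples of the hyperbolic metric show.
Letting $r$ tend to infinity gives back the minimal entropy inequality of~\cite{BCG95}.
Since $c_n$ depends neither on~$M$ nor on~$g$, we also obtain an explicit radius in Theorem~\ref{theo:BCG}.

\begin{corollary} \label{coro:hyp}
In Theorem~\ref{theo:hyp}, suppose that $\vol(M,g)<\vol(M,\hyp)$, so that $\kappa>1$.
Then $V(x_0,r)>V_1(r)$ for every
\[
r>r_0=\frac{n\log\kappa+\log(1/c_n)}{(n-1)(\kappa-1)}.
\]
In particular, if $\vol(M,g)\leq\delta_n\vol(M,\hyp)$, then $V(x_0,r)>V_1(r)$ for every $r\geq1$.
\end{corollary}

The last assertion contains the ball comparisons of Sabourau, Alpert and Zhang for hyperbolic manifolds.
It extends to all manifolds of nonzero simplicial volume~$\|M\|$, including all those of negative curvature.
Neither the Tits alternative used in~\cite{Sab} nor the residual finiteness used in~\cite{Zh} is needed.

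\begin{theorem} \label{theo:simpl}
Let $M$ be a closed oriented Riemannian $n$-manifold, $n\geq2$, with $\|M\|>0$.
There is a point $x_0\in\tM$ such that $V(x_0,r)\geq c_nV_\kappa(r)$ for every $r>0$, where
\[
\kappa=\frac{\sqrt n}{n-1}\left(\frac{\|M\|}{n!\,\vol(M)}\right)^{1/n}.
\]
In particular, if $\vol(M)\leq\delta_n\|M\|$, then $V(x_0,r)>V_1(r)$ for every $r\geq1$.
\end{theorem}

We do not prove Conjecture~\ref{conj}, since our inequalities lose the factor~$c_n$.
For a single center, however, some loss is necessary.

\begin{proposition} \label{prop:ex}
Every closed hyperbolic manifold carries metrics~$g$ with $\vol(M,g)<\vol(M,\hyp)$, arbitrarily $C^\infty$-close to~$\hyp$, such that every $x\in\tM$ satisfies $V(x,r)<V_1(r)$ for some $r>0$.
\end{proposition}

Thus the version of Conjecture~\ref{conj} with one center for all radii is false, and Theorem~\ref{theo:hyp} shows that it fails by at most a dimensional factor.

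\medskip

Let us describe the proof.
The method of~\cite{BCG95} bounds the volume of~$M$ from below as soon as $\tM$ has an equivariant map with small derivative to a Hilbert sphere.
Call a point \emph{thick} if its balls of radius $r\leq1$ have volume at least $\varepsilon r^n$.
We show that if every thick point has one ball which is too small, then such a map exists near the thick points.
The radii of these balls are unrelated, and the balls have to be combined with suitable weights, which we find by solving a linear equation.

Away from the thick points there is no bound on the map.
The collapsing theorems of~\cite{Guth11,LLNR,Sab} suggest that this region does not matter topologically.
But the map has to be modified along the boundary of the region, and a sharp inequality leaves no room to pay for this.
We therefore prove that the fundamental cycle can be moved to the thick points with \emph{no} increase in volume, even if the newly created volume is counted with a large weight; see Theorem~\ref{theo:local}.

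Replacing a ball of a cycle with an isoperimetric filling of its boundary goes back to Gromov~\cite{Gro83} and was developed by Wenger~\cite{Wen05,Wen08} and in~\cite{LLNR}.
The balls we use are Guth's good balls~\cite{Guth11}.
The order of the replacements is what matters here: treating a Vitali family from its smallest ball to its largest reduces the volume by a fixed factor in every collapsed region simultaneously.
To work equivariantly in the presence of short loops, we borrow from Braun and Sauer~\cite{BS} the use of a free action on the Cantor set.

\medskip

Section~\ref{sec:local} contains the localization theorem.
In Section~\ref{sec:balls}, we construct the map to the sphere and prove Theorems~\ref{theo:hyp} and~\ref{theo:simpl}.
Proposition~\ref{prop:ex} is proved in Section~\ref{sec:ex}.

\section{Thick points and volume localization} \label{sec:local}

In this section and the next, $M$ is a closed connected oriented Riemannian $n$-manifold with $n\geq2$ and infinite fundamental group~$\Gamma$.
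Balls and neighborhoods~$N_\delta(\cdot)$ are open unless stated otherwise.
The ball~$tB$ has the same center as~$B$ and $t$ times its radius.

\medskip

Fix $x_*\in\tM$.
Let $E$ be the space of functions $u:\tM\to\R$ such that $u-d(x_*,\cdot)$ is bounded, with the supremum distance.
It is an affine copy of~$\ell^\infty(\tM)$ on which $\Gamma$ acts by isometries, and $x\mapsto d(x,\cdot)$ is an equivariant isometric embedding.
We regard $\tM$ as a subset of~$E$.
A bounded set meets only finitely many translates of another bounded set.
Set
\begin{equation} \label{eq:chi}
g_\gamma(z)=\big(1+d(z,\Gamma x_*)-d(z,\gamma x_*)\big)_+,\qquad \chi=g_e\Big/\sum_{\gamma}g_\gamma .
\end{equation}
Then $\max_\gamma g_\gamma=1$ and $\sum_\gamma\chi\circ\gamma=1$.
The support of~$\chi$ meets each $N_\delta(\tM)$ in a bounded set.

We use the integral currents of Ambrosio and Kirchheim~\cite{AK}, with mass~$\M(T)$ and mass measure~$\|T\|$.
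Let us recall what we need.

\begin{theorem} \label{theo:currents}
Let $T$ be a compactly supported integral $n$-current in~$E$.
\begin{enumerate}
\item If $\partial T$ vanishes in $B(z,b)$, then $T\res B(z,t)$ is an integral current for almost every $t\in(0,b)$, and
\[
\int_0^b\M\big(\partial(T\res B(z,t))\big)\,dt\leq\|T\|(B(z,b)).
\]
\item For $\|T\|$-almost every~$x$, we have $\liminf_{r\to0}r^{-n}\|T\|(B(x,r))>0$.
\item Every compactly supported integral $(n-1)$-cycle~$C$ in a closed ball bounds a compactly supported integral current~$W$ in that ball with $\M(W)\leq D_n\M(C)^{\frac n{n-1}}$.
\end{enumerate}
\end{theorem}

The first item is the slicing theorem~\cite[\S5]{AK}.
The second follows from~\cite[\S9]{AK} and~\cite{Kir}.
The inequality in the third holds in every Banach space~\cite{Wen05}.
To control the support of~$W$, note that a closed ball of~$E$ is an injective metric space.
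It therefore contains a copy of the injective hull of~$\spt\,C$, which is compact and is a $1$-Lipschitz retract of~$E$; see~\cite{Lang}.

\medskip

By~\cite{HM}, the group~$\Gamma$ has a free continuous action on a Cantor set~$\Omega$ which preserves a Borel probability measure~$P$.

\begin{definition}
An \emph{admissible cycle} is a family $Z=(Z_\omega)_{\omega\in\Omega}$ of the form
\begin{equation} \label{eq:adm}
Z_\omega=[\tM]+\sum_{j=1}^J\sum_{\gamma\in\Gamma}\mathbf 1_{A_j}(\gamma^{-1}\omega)\,\gamma_\#C_j,
\end{equation}
where the $A_j\subseteq\Omega$ are clopen sets and the $C_j$ are compactly supported integral $n$-cycles in~$E$.
The constant family $[\tM]$ is denoted by~$Z^0$.

Let $\Lambda=n^{n/2}$, and let $w$ be the function equal to~$1$ on~$\tM$ and to~$\Lambda$ on $E\setminus\tM$.
The \emph{weighted mass} of~$Z$ is the family of measures $\mu_\omega=w\|Z_\omega\|$.
Its \emph{mean} on a $\Gamma$-invariant Borel set~$A$ is
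\[
\bar\mu(A)=\int_\Omega\int_A\chi\,d\mu_\omega\,dP(\omega).
\]
\end{definition}

The sum~\eqref{eq:adm} is finite on bounded sets, and $Z_{\gamma\omega}=\gamma_\#Z_\omega$.
The restriction of~$Z_\omega$ to a bounded set is a locally constant function of~$\omega$, so it takes finitely many values.
All the~$Z_\omega$ are carried by the closed set $K_Z=\tM\cup\bigcup_{j,\gamma}\gamma\,\spt\,C_j$, on which $\Gamma$ acts cocompactly.

Means of other equivariant families of measures are defined in the same way.
If $\sigma_\omega$ is a locally constant family of finite measures with bounded support, the invariance of~$P$ gives
\begin{equation} \label{eq:unfold}
\nu_\omega=\sum_\gamma\gamma_*\sigma_{\gamma^{-1}\omega}\quad\Longrightarrow\quad\bar\nu(A)=\int_\Omega\sigma_\omega(A)\,dP(\omega)
\end{equation}
for every invariant set~$A$.
In particular, the weighted mass of~$Z^0$ has total mean~$\vol(M)$.

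\begin{definition}
Let $Z$ and~$Z'$ be admissible cycles with weighted masses $\mu$ and~$\mu'$.
We write $Z'\prec_\delta Z$ if
\[
\mu'_\omega(A)\leq\mu_\omega(N_\delta A)
\]
for every~$\omega$ and every Borel set~$A$, and if $\bar\mu'(A)\leq\bar\mu(N_\delta A)$ whenever $A$ is invariant.
\end{definition}

Clearly, $Z''\prec_{\delta'}Z'\prec_\delta Z$ implies $Z''\prec_{\delta+\delta'}Z$.
The next lemma is the basic step.
The point is that one cycle~$Z'$ works for all centers~$z$.

\begin{lemma} \label{lem:pass}
There is $\varepsilon_1=\varepsilon_1(n)>0$ with the following property.
For every admissible cycle~$Z$, all $0<r<s$ and every $\tau>0$, there is an admissible cycle $Z'\prec_rZ$ such that, for all $\omega\in\Omega$ and $z\in E$,
\[
\mu_\omega(B(z,s))\leq\varepsilon_1r^n\quad\Longrightarrow\quad\mu'_\omega(B(z,s-r))\leq\eta\,\mu_\omega(B(z,s))+\tau,
\]
where $\eta=2^{-n-1}$.
\end{lemma}

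\begin{proof}
Choose $\varepsilon_1$ so that
\begin{equation} \label{eq:eps1}
4\Lambda D_n\,(50^n\varepsilon_1)^{\frac1{n-1}}\,100^{n+1}\leq\eta.
\end{equation}

\noindent\underline{\it Step 1. Good balls.}
A ball~$B$ of radius~$\rho$ is \emph{good} for~$\omega$ if
\[
\mu_\omega(10B)\leq100^{n+1}\mu_\omega(B)\qquad\text{and}\qquad\mu_\omega(10B)\leq\varepsilon_1(50\rho)^n.
\]
A point $x\in K_Z$ is \emph{light} for~$\omega$ if $\mu_\omega(B(x,r))\leq\varepsilon_1r^n$.

Let $r_k=100^{-k}r$, and fix a large integer~$k_0$.
For each $1\leq k\leq k_0$, cover~$K_Z$ by the translates of finitely many balls of radius~$r_k$, and double all these balls.
This gives a family of \emph{candidate} balls~$\gamma B_a$, indexed by $\gamma\in\Gamma$ and by $a$ in a finite set.

For a light point~$x$, let $k(x)$ be the least $k\geq1$ such that
\[
\mu_\omega(B(x,r_{k-1}))\leq100^{n+1}\mu_\omega(B(x,r_k)),
\]
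with $k(x)=\infty$ if there is none.
By minimality,
\begin{equation} \label{eq:decay}
\mu_\omega(B(x,r_k))\leq100^{-k}\varepsilon_1r_k^n\qquad\text{for }0\leq k<k(x).
\end{equation}
If $k=k(x)\leq k_0$, there is a candidate~$B$ of radius~$2r_k$ with
\[
B(x,r_k)\subseteq B\subseteq10B\subseteq B(x,r_{k-1}).
\]
This ball is good, by the definition of~$k(x)$ and by~\eqref{eq:decay} for $k-1$.

Let $L_\omega$ be the set of light points with $k(x)>k_0$.
By~\eqref{eq:decay} and Theorem~\ref{theo:currents}(2), the $\mu_\omega$-measure of its intersection with a bounded set tends to zero as $k_0\to\infty$.
Every ball of radius~$s$ which meets~$K_Z$ can be translated into a fixed bounded set, near which $Z_\omega$ takes finitely many values.
Hence we can choose~$k_0$ so that
\begin{equation} \label{eq:rest}
\mu_\omega(L_\omega\cap B(z,s))\leq\tau\qquad\text{for all }\omega\text{ and }z.
\end{equation}

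\medskip

\noindent\underline{\it Step 2. Selection.}
Let $\Sigma$ be the finite set of $\gamma\neq e$ such that $\gamma(10B_a)$ meets~$10B_a$ for some~$a$.
Since the action on~$\Omega$ is free, there is a finite clopen partition $\Omega=\bigsqcup\Omega_l$ with $\gamma\Omega_l\cap\Omega_l=\emptyset$ for all $\gamma\in\Sigma$.
Given~$\omega$, assign to the candidate~$\gamma B_a$ the color~$(a,l)$, where $\gamma^{-1}\omega\in\Omega_l$.
The tenfold enlargements of distinct candidates of the same color are disjoint.

Order the finitely many colors by nonincreasing radius.
Going through the colors in this order, select every good candidate which is disjoint from the balls already selected.
The selected balls~$B_i=B(z_i,\rho_i)$ are disjoint.
Every good candidate meets one of them of at least the same radius.
So the balls~$3B_i$ cover all light points outside~$L_\omega$.

\medskip

\noindent\underline{\it Step 3. Replacement.}
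Now go through the colors in the \emph{opposite} order, starting with the cycle~$Z_\omega$.
When we reach a selected ball~$B_i$, let $Y$ be the current cycle.
By Theorem~\ref{theo:currents}(1), there is $t\in(3\rho_i,4\rho_i)$ such that $Y_i=Y\res B(z_i,t)$ is an integral current with
\[
\M(\partial Y_i)\leq\|Y\|(4B_i)/\rho_i.
\]
Let $W_i$ be a filling of~$\partial Y_i$ in the closed ball of radius~$t$, as in Theorem~\ref{theo:currents}(3).
Replace~$Y$ with $Y-Y_i+W_i$.
We claim that
\begin{equation} \label{eq:W}
\Lambda\,\M(W_i)\leq\eta\,\mu_\omega(B_i).
\end{equation}

Assume this for the earlier balls~$B_j$, which have radius $\rho_j\leq\rho_i$.
If $\spt\,W_j$ meets~$4B_i$, then $B_j\subseteq10B_i$.
Since the~$B_j$ are disjoint, we get $\|Y\|(4B_i)\leq2\mu_\omega(10B_i)$.
Therefore
\[
\M(W_i)\leq D_n\left(\frac{2\mu_\omega(10B_i)}{\rho_i}\right)^{\frac n{n-1}}\leq4D_n\left(\frac{\mu_\omega(10B_i)}{\rho_i^n}\right)^{\frac1{n-1}}\mu_\omega(10B_i).
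\]
As $B_i$ is good, the claim follows from~\eqref{eq:eps1}.

Replacements of the same color take place in disjoint balls, and we perform them simultaneously.
For each color, the data which determine the replacement in~$B_a$ are locally constant in~$\omega$.
We make one choice of~$t$ and~$W_i$ for each of their finitely many values, and use in~$\gamma B_a$ the translate of the choice made for~$\gamma^{-1}\omega$.
Each $W_i-Y_i$ is a compactly supported integral cycle, so the final family~$Z'$ is admissible.

\medskip

\noindent\underline{\it Step 4. Estimates.}
By construction,
\begin{equation} \label{eq:mu'}
\mu'_\omega\leq\mu_\omega\res\Big(E\setminus\bigcup_i3B_i\Big)+\Lambda\sum_i\|W_i\|.
\end{equation}
If $\spt\,W_i$ meets a set~$A$, then $B_i\subseteq N_rA$, because $5\rho_i<r$.
Since the~$B_i$ are disjoint, \eqref{eq:W} and~\eqref{eq:mu'} give $\mu'_\omega(A)\leq\mu_\omega(N_rA)$.
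When $A$ is invariant, \eqref{eq:W} and~\eqref{eq:unfold} show that the mean of $\Lambda\sum\|W_i\|$ is at most the mean of $\sum\mu_\omega\res B_i$, both sums running over the~$i$ for which $\spt\,W_i$ meets~$A$.
Thus $Z'\prec_rZ$.

Finally, suppose that $\mu_\omega(B(z,s))\leq\varepsilon_1r^n$.
Then every point of $K_Z\cap B(z,s-r)$ is light.
On $B(z,s-r)$, the first term of~\eqref{eq:mu'} is at most~$\tau$ by~\eqref{eq:rest}, and the second is at most $\eta\,\mu_\omega(B(z,s))$ by~\eqref{eq:W}.
\end{proof}

Iterating the lemma almost empties all the balls which are collapsed at a given scale.

\begin{lemma} \label{lem:scale}
For every admissible cycle~$Z$ and all $s,\tau>0$, there is an admissible cycle $Z'\prec_{s/2}Z$ such that, for all $\omega$ and~$z$,
\[
\mu_\omega(B(z,3s))\leq4^{-n}\varepsilon_1s^n\quad\Longrightarrow\quad\mu'_\omega(B(z,2s))\leq\tau.
\]
\end{lemma}

\begin{proof}
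Let $r_j=2^{-j-2}s$, $s_0=3s$ and $s_{j+1}=s_j-r_j$.
Then $\sum r_j=s/2$ and $s_j\geq2s$.
Apply Lemma~\ref{lem:pass} successively with the parameters $(r_j,s_j,\eta\varepsilon_1r_j^n)$, and let $\mu^j$ be the weighted mass after $j$ applications.
If $\mu^j_\omega(B(z,s_j))\leq\varepsilon_1r_j^n$, then
\[
\mu^{j+1}_\omega(B(z,s_{j+1}))\leq2\eta\,\varepsilon_1r_j^n=\varepsilon_1r_{j+1}^n.
\]
The hypothesis is the case $j=0$.
Stop when $\varepsilon_1r_j^n\leq\tau$.
\end{proof}

\begin{definition}
Let $\varepsilon=\min\{32^{-n}\varepsilon_1,\omega_n/2\}$, where $\omega_n$ is the volume of the Euclidean unit ball.
For $t>0$, set
\[
\TT_t=\{x\in\tM\mid V(x,r)\geq\varepsilon r^n\text{ for every }r\leq t\}.
\]
The points of $\TT=\TT_1$ are called \emph{thick}.
\end{definition}

We can now prove the localization theorem.

\begin{theorem} \label{theo:local}
For every $\tau>0$, there is an admissible cycle $Z\prec_{1/4}Z^0$ whose weighted mass satisfies
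\[
\bar\mu(E)\leq\vol(M)\qquad\text{and}\qquad\bar\mu\big(E\setminus N_{1/4}(\TT)\big)\leq\tau.
\]
\end{theorem}

\begin{proof}
The first inequality follows from $Z\prec_{1/4}Z^0$.
Consider the following statement.

\smallskip
$(H_s)$ For every $\tau>0$, there is $Z\prec_sZ^0$ with $\bar\mu(E\setminus N_s(\TT_{4s}))\leq\tau$.
\smallskip

\noindent
For small~$s$ we have $\TT_{4s}=\tM$, so $(H_s)$ holds with $Z=Z^0$.
We want $(H_{1/4})$, and it is enough to show that $(H_s)$ implies~$(H_{2s})$.

Take $Z$ as in~$(H_s)$, and let $Z'\prec_{s/2}Z$ be given by Lemma~\ref{lem:scale} with the same $s$ and~$\tau$.
Then $Z'\prec_{2s}Z^0$.
The complement of $N_{2s}(\TT_{8s})$ is covered by the invariant sets
\[
A_1=E\setminus N_{3s/2}(\TT_{4s})\qquad\text{and}\qquad A_2=N_{3s/2}(\TT_{4s}\setminus\TT_{8s}).
\]
Since $N_{s/2}A_1$ is disjoint from $N_s(\TT_{4s})$, we have $\bar\mu'(A_1)\leq\tau$.

If $y\in\TT_{4s}\setminus\TT_{8s}$, then $V(y,r)<\varepsilon r^n$ for some $r\in(4s,8s]$.
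As $Z\prec_sZ^0$, it follows that
\[
\mu_\omega(B(y,3s))\leq V(y,4s)\leq8^n\varepsilon s^n\leq4^{-n}\varepsilon_1s^n.
\]
Hence $\mu'_\omega(B(y,2s))\leq\tau$ for every~$\omega$.
By compactness of~$M$, the set~$A_2$ is covered by the translates of finitely many such balls~$B(y,2s)$, and their number~$q$ does not depend on~$\tau$.
By~\eqref{eq:unfold}, $\bar\mu'(A_2)\leq q\tau$.
Since $\tau$ is arbitrary, $(H_{2s})$ follows.
\end{proof}

\section{Spherical volume and volume of large balls} \label{sec:balls}

Topology enters through a dual version of the spherical volume of~\cite{BCG91}.

\begin{definition}
Let $I$ be a free $\Gamma$-set with finitely many orbits.
Let $S(I)$ be the set of finitely supported unit vectors of~$\ell^2(I)$.
A \emph{form} on~$S(I)$ is a compatible family of smooth forms on the unit spheres of~$\R^F$, for $F\subseteq I$ finite.
A map $\Phi$ from $\tM$ or~$E$ to~$S(I)$ is a \emph{spherical map} if it is equivariant and if, on each bounded set, it is Lipschitz and has only finitely many nonzero coordinates.

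We denote by~$\VV(M)$ the supremum of the numbers~$D$ with the following property.
For every~$I$, there is a closed $\Gamma$-invariant $n$-form~$\alpha$ on~$S(I)$, of comass at most~$1$, such that $|\int_M\Phi^*\alpha|\geq D$ for every spherical map $\Phi:\tM\to S(I)$.
\end{definition}

The next proposition restates, in the form we need, Gromov's smoothing inequality~\cite{Gro82} and the barycenter method~\cite{BCG95,BCG99}.
Barycenters of measures in the interior were used in this way by Sambusetti~\cite{Sam}.

\begin{proposition} \label{prop:calib}
We have $\VV(M)\geq\|M\|/(2^nn!)$.
Furthermore, if $n\geq3$ and $f:M\to X$ is a map to a closed oriented $n$-manifold of sectional curvature at most~$-1$, then
\[
\VV(M)\geq\left(\frac{n-1}{2\sqrt n}\right)^n|\deg f|\,\vol(X).
\]
\end{proposition}

\begin{proof}
By~\cite{Gro82}, there is an alternating $\Gamma$-invariant cocycle~$c$ on~$\Gamma^{n+1}$ with $|c|\leq1$ whose value on~$[M]$ is~$\|M\|$.
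Pull it back by an equivariant map $I\to\Gamma$.
For $u\in S(I)$, put $p_i=u_i^2$ and
\[
\alpha=\frac1{2^nn!}\sum_{i_0,\dots,i_n}c(i_0,\dots,i_n)\,p_{i_0}\,dp_{i_1}\wedge\dots\wedge dp_{i_n}.
\]
The sum is the Whitney form of~$c$.
It is closed, and its pullback by any spherical map represents the class of~$c$.
For a tangent vector~$v$, we have $\sum_i|dp_i(v)|\leq2|v|$, so $\alpha$ has comass at most~$1$.

For the second inequality, choose an $f_*$-equivariant family of points $o_i\in\tilde X$, and let $b_i=\log\cosh d(o_i,\cdot)$.
These functions are smooth and proper.
By Hessian comparison,
\[
|db_i|<1\qquad\text{and}\qquad\Hess\,b_i\geq g_X-db_i\otimes db_i.
\]
Hence $\sum u_i^2b_i$ has a unique minimum point~$\beta(u)$, which depends smoothly and equivariantly on~$u\in S(I)$.
At this point, let $H=\sum u_i^2\,db_i\otimes db_i$ and $K=\sum u_i^2\,\Hess\,b_i$.
Then ${\rm tr}\,H<1$ and $K\geq{\rm Id}-H$.
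Differentiating $\sum u_i^2\,db_i=0$, we obtain
\[
|K(d\beta(v),\xi)|=2\Big|\sum u_iv_i\,db_i(\xi)\Big|\leq2\,|v|\,H(\xi,\xi)^{1/2}.
\]
So, on every tangent $n$-plane,
\[
\Jac\,\beta\leq\frac{2^n(\det H)^{1/2}}{\det({\rm Id}-H)}\leq\left(\frac{2\sqrt n}{n-1}\right)^n.
\]
The last inequality is proved in~\cite[Appendix~B]{BCG95} for $n\geq3$ and ${\rm tr}\,H=1$.
It extends to smaller traces because the quotient increases with the eigenvalues of~$H$.
Take $\alpha=\big(\frac{n-1}{2\sqrt n}\big)^n\beta^*d\vol_{\tilde X}$.
For every spherical map~$\Phi$, the map $\beta\circ\Phi$ descends to a map $M\to X$ homotopic to~$f$, which gives the result.
\end{proof}

We now show that slow growth around the thick points produces a spherical map with small derivative.
Let $a=\frac12e^{-24}\varepsilon$.

\begin{lemma} \label{lem:map}
Suppose that for every $y\in\TT$ there is $R\geq1$ with $V(y,R)<a\,e^{2R}$.
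Then there are a spherical map $\Phi:E\to S(I)$ and a number $\lambda<1$ such that
\begin{enumerate}
\item $\Phi$ is locally $\lambda$-Lipschitz on~$N_1(\TT)$;
\item $\Jac(\Phi|_{\tM})\leq\lambda^nn^{-n/2}$ almost everywhere on $\tM\cap N_1(\TT)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\TT$ is empty, normalize the family $(g_\gamma)$ of~\eqref{eq:chi}.
Otherwise, partition $\tM\cap N_1(\TT)$ equivariantly into Borel sets~$Q_i$ of diameter less than~$1$, indexed by a free $\Gamma$-set~$I_0$ with finitely many orbits.
Let $v_i=\vol(Q_i)$, and discard the sets with $v_i=0$.
Choose equivariantly points $y_i\in\TT$ with $Q_i\subseteq B(y_i,2)$, and radii $R_i\geq1$ with $V(y_i,R_i)<a\,e^{2R_i}$.
Since $V(y_i,1)\geq\varepsilon$, we have $R_i>12$.
Setting $\theta_i=e^{24-2R_i}$, we get
\begin{equation} \label{eq:theta}
\theta_i\,V(y_i,R_i)<\varepsilon/2.
\end{equation}

Define
\[
\varphi_i(t)=
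\begin{cases}
1&\text{if }0\leq t\leq5,\\
e^{5-t}&\text{if }5\leq t\leq R_i-7,\\
e^{12-R_i}(R_i-6-t)_+&\text{if }t\geq R_i-7.
\end{cases}
\]
Let $\psi_i(t)$ be the largest absolute value of a one-sided derivative of~$\varphi_i$ at~$t$.
Then
\begin{equation} \label{eq:phi}
\psi_i(t)^2-\varphi_i(t)^2\leq-\mathbf 1_{\{t<5\}}+\theta_i\mathbf 1_{\{t\leq R_i-6\}}.
\end{equation}
We look for weights which make the negative terms dominate the positive ones.

On $\Gamma$-invariant functions~$m$ on~$I_0$, consider the positive operator
\[
(\mathcal Am)_i=\frac1\varepsilon\sum_{k\,:\,Q_i\subseteq B(y_k,R_k)}m_kv_k\theta_k
\]
and the norm $\|m\|=\sum_{i\in I_0/\Gamma}v_i|m_i|$.
Exchanging the sums over the orbits of pairs~$(i,k)$ and using~\eqref{eq:theta}, we find
\[
\|\mathcal Am\|\leq\frac1\varepsilon\sum_{k\in I_0/\Gamma}|m_k|\,v_k\,\theta_k\,V(y_k,R_k)\leq\frac12\|m\|.
\]
Hence the equation $m=1+\mathcal Am$ has a positive solution $m=\sum_{j\geq0}\mathcal A^j1$.

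Let $z\in N_1(\TT)$, and choose $y\in\TT$ with $d(z,y)<1$.
Let $J$ be the set of~$i$ such that $Q_i$ meets~$B(y,1)$.
Since $y$ is thick, $\sum_{i\in J}v_i\geq\varepsilon$.
For $i\in J$, we have $d(z,y_i)<4$ and $Q_i\subseteq B(z,6)$.
So $Q_i\subseteq B(y_k,R_k)$ whenever $d(z,y_k)\leq R_k-6$.
The equation for~$m$ then gives
\[
\sum_{i\in J}m_iv_i\geq\varepsilon+\sum_{k\,:\,d(z,y_k)\leq R_k-6}m_kv_k\theta_k.
\]
Together with~\eqref{eq:phi}, this yields
\[
\sum_im_iv_i\,(\psi_i^2-\varphi_i^2)(d(z,y_i))\leq-\varepsilon.
\]
The sum $\sum m_iv_i\varphi_i^2$ is bounded on~$N_1(\TT)$.
Thus there is $\lambda<1$ such that
\begin{equation} \label{eq:energy}
\sum_im_iv_i\,\psi_i(d(z,y_i))^2\leq\lambda^2\sum_im_iv_i\,\varphi_i(d(z,y_i))^2\qquad\text{on }N_1(\TT).
\end{equation}

Let $I=I_0\sqcup\Gamma$, and define $F:E\to\ell^2(I)$ by
\[
F_i(z)=\sqrt{m_iv_i}\;\varphi_i(d(z,y_i)),\qquad F_\gamma(z)=\min\{g_\gamma(z),(d(z,\TT)-1)_+\}.
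\]
If $d(z,\TT)<2$, some $y_i$ lies within distance~$5$ of~$z$.
Otherwise, some $F_\gamma(z)$ equals~$1$.
So $|F|$ is bounded away from zero, and $\Phi=F/|F|$ is a spherical map.

The coordinates~$F_\gamma$ vanish on~$N_1(\TT)$.
By~\eqref{eq:energy}, the pointwise Lipschitz constant of~$\Phi$ is at most~$\lambda$ on this open set, which proves~(1).
On $\tM\cap N_1(\TT)$, the same inequality gives $\sum_i|\nabla\Phi_i|^2\leq\lambda^2$ almost everywhere.
The arithmetic--geometric mean inequality then gives~(2).
\end{proof}

Here is the general form of our result.

\begin{theorem} \label{theo:ball}
For every $n\geq2$ there is $c_n\in(0,1)$ with the following property.
Let $M$ be a closed connected oriented Riemannian $n$-manifold with infinite fundamental group, and let $\kappa>0$ satisfy
\[
\left(\frac{(n-1)\kappa}{2\sqrt n}\right)^n\vol(M)\leq\VV(M).
\]
Then there is $x_0\in\tM$ such that $V(x_0,r)\geq c_nV_\kappa(r)$ for every $r>0$.
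\end{theorem}

\begin{proof}
After rescaling the metric, we can assume that $(n-1)\kappa=2$.
The hypothesis becomes
\begin{equation} \label{eq:hyp}
n^{-n/2}\vol(M)\leq\VV(M).
\end{equation}
For this value of~$\kappa$, we have $V_\kappa(r)\leq C_nr^n$ when $r\leq1$ and $V_\kappa(r)\leq C_ne^{2r}$ when $r\geq1$.
It is therefore enough to find a thick point~$x_0$ with $V(x_0,r)\geq a\,e^{2r}$ for every $r\geq1$.

Suppose that there is none, and let $\Phi:E\to S(I)$ and $\lambda<1$ be given by Lemma~\ref{lem:map}.
By equivariance, $\Phi$ is locally $L$-Lipschitz on~$N_1(\tM)$ for some~$L$.
Let $\alpha$ be any closed invariant $n$-form on~$S(I)$ of comass at most~$1$.

For an admissible cycle~$Z$ as in~\eqref{eq:adm}, the invariance of $P$ and~$\alpha$, together with $\sum\chi\circ\gamma=1$, gives
\[
\int_\Omega\big(\Phi_\#(Z_\omega\res\chi)\big)(\alpha)\,dP(\omega)=\int_M\Phi^*\alpha+\sum_jP(A_j)\,(\Phi_\#C_j)(\alpha).
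\]
Each $\Phi_\#C_j$ is a cycle in a finite-dimensional sphere.
We can take this sphere of dimension greater than~$n$, and then $\alpha$ is exact on it.
So the last sum vanishes.

Now let $Z$ be given by Theorem~\ref{theo:local}.
It is supported in~$N_1(\tM)$.
We split~$Z_\omega$ into three parts and estimate their contributions to the left-hand side.

\begin{itemize}
\item On $\tM\cap N_1(\TT)$, the current~$Z_\omega$ is $[\tM]$ multiplied by an integer-valued function.
By Lemma~\ref{lem:map}(2), this part contributes at most $\lambda^nn^{-n/2}$ times its mean weighted mass.
\item On $N_1(\TT)\setminus\tM$, the map~$\Phi$ multiplies mass by at most~$\lambda^n$, by Lemma~\ref{lem:map}(1).
The weight there is $\Lambda=n^{n/2}$, so this part also contributes at most $\lambda^nn^{-n/2}$ times its mean weighted mass.
\item The remaining part contributes at most $L^n\tau$.
\end{itemize}
Since $\bar\mu(E)\leq\vol(M)$, we obtain
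\[
\Big|\int_M\Phi^*\alpha\Big|\leq\lambda^nn^{-n/2}\vol(M)+L^n\tau.
\]
The numbers $\lambda$ and~$L$ do not depend on $\tau$ or~$\alpha$.
Hence $\VV(M)\leq\lambda^nn^{-n/2}\vol(M)$, which contradicts~\eqref{eq:hyp}.
\end{proof}

Theorem~\ref{theo:ball} and Proposition~\ref{prop:calib} give the following statement at once.

\begin{corollary} \label{coro:degree}
Let $f:M\to X$ be a map of nonzero degree between closed oriented Riemannian $n$-manifolds, $n\geq3$, where $X$ has sectional curvature at most~$-1$.
Define~$\kappa$ by $\kappa^n\,\vol(M)=|\deg f|\,\vol(X)$.
Then there is $x_0\in\tM$ such that $V(x_0,r)\geq c_nV_\kappa(r)$ for every $r>0$.
\end{corollary}

\begin{proof}[Proofs of Theorem~\ref{theo:hyp}, Corollary~\ref{coro:hyp} and Theorem~\ref{theo:simpl}]
Passing to the orientation cover changes neither $\tM$ nor~$\kappa$.
So Theorem~\ref{theo:hyp} is Corollary~\ref{coro:degree} applied to the identity map $(M,g)\to(M,\hyp)$.
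The first assertion of Theorem~\ref{theo:simpl} follows from Theorem~\ref{theo:ball} and Proposition~\ref{prop:calib}, since $\|M\|>0$ forces $\Gamma$ to be infinite.

Finally, $V_1'\geq(n-1)V_1$.
For $\kappa>1$, this gives
\[
V_\kappa(r)=\kappa^{-n}V_1(\kappa r)\geq\kappa^{-n}e^{(n-1)(\kappa-1)r}\,V_1(r).
\]
Hence $c_nV_\kappa(r)>V_1(r)$ for $r>r_0$.
Since $r_0$ tends to zero as $\kappa$ tends to infinity, the assertions about $r\geq1$ follow.
\end{proof}

\section{Loss of a constant at a single center} \label{sec:ex}

In this section, we prove Proposition~\ref{prop:ex} by a conformal perturbation concentrated near one point.
Distances and integrals on $M$ and~$\tM$ refer to the hyperbolic metric.

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Let $u$ be a smooth function on~$M$, and let $g_t=e^{2tu}\,\hyp$.
For small~$t$, this metric is negatively curved, so $V(x,r)$ depends smoothly on~$(t,x,r)$.
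The derivative of a distance at $t=0$ is the integral of~$u$ along the geodesic.
It follows that the derivative of~$V(x,r)$ is
\[
\mathcal Lu(x,r)=\int_{B(x,r)}u(y)\left(n-\Big(\frac{\sinh r}{\sinh d(x,y)}\Big)^{n-1}\right)dy.
\]
By compactness of~$M$, it is enough to find~$u$ with $\int_Mu<0$ such that every~$x$ satisfies $\mathcal Lu(x,r)<0$ for some $r>0$.

On~$\R^n$, consider the radial function
\[
U(y)=\frac{n-|y|^2}{(1+|y|^2)^{\frac{n+3}2}}.
\]
It is a negative multiple of the time derivative of the Poisson kernel at time~$1$, so its Fourier transform is a positive multiple of $|\xi|e^{-|\xi|}$.
Consequently, $\int U=0$, and $U*|y|^{1-n}$ is a positive multiple of $(1+|y|^2)^{-\frac{n+1}2}$.

Fix $p\in M$ and a smooth cutoff~$\zeta$, with $0\leq\zeta\leq1$, equal to~$1$ near~$p$ and supported in a small ball around~$p$.
Since $\int U=0$ and $|U(y)|\leq C|y|^{-n-1}$, the integral of $\zeta\,U(d(p,\cdot)/s)$ over~$M$ is $O(s^{n+1})$ as $s\to0$.
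So for a suitable $A>0$ and all small~$s$, the function
\[
u=\zeta\,U(d(p,\cdot)/s)-As^{n+1}
\]
has negative integral.
Let $d_x$ be the distance from $x\in\tM$ to the set of lifts of~$p$, and let $\ell$ be a large number.
The constants $b$ and~$C$ below are positive and independent of $s$, $\ell$ and~$x$.

\medskip

\noindent\underline{\it Case 1.}
Suppose that $d_x\geq\ell s$, and take $r=d_x-(\sqrt n+1)s$.
Then $\ell s/2\leq r\leq{\rm diam}(M)$, and $u<0$ on~$B(x,r)$.

The integrand of~$\mathcal Lu(x,r)$ is positive only where $\sinh d(x,y)<n^{-\frac1{n-1}}\sinh r$.
Such points satisfy $d(x,y)\leq(1-b)r$.
They are at distance at least~$br$ from the lifts of~$p$, so $|u|\leq C(s/r)^{n+1}$ there.
Their total contribution is at most $Cs^{n+1}/r\leq2Cs^n/\ell$.

On the other hand, consider the ball of radius~$s$ inside~$B(x,r)$ which is tangent to the boundary in the direction of a nearest lift of~$p$.
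On this ball $u\leq-b$, and the second factor of the integrand is at least~$\frac12$ when $\ell$ is large and $s$ is small.
It contributes at most $-b's^n$, with $b'>0$ independent of $s$, $\ell$ and~$x$.
We can therefore fix~$\ell$ so that $\mathcal Lu(x,r)<0$ for all small~$s$.

\medskip

\noindent\underline{\it Case 2.}
Suppose that $d_x\leq\ell s$, and take $r=\rho s$.
Write $x=\exp(s\xi)$ at a nearest lift of~$p$, with $|\xi|\leq\ell$.
As $s\to0$, the quantity $s^{-n}\mathcal Lu(x,\rho s)$ converges, uniformly in~$\xi$, to
\[
n\int_{|y-\xi|<\rho}U(y)\,dy-\rho^{n-1}\int_{|y-\xi|<\rho}\frac{U(y)}{|y-\xi|^{n-1}}\,dy.
\]
As $\rho\to\infty$, the first integral tends to zero and the second tends to a positive limit, uniformly for $|\xi|\leq\ell$.
Fixing $\rho$ large, and then $s$ small, we get $\mathcal Lu(x,\rho s)<0$.
\end{proof}

\end{document}
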